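\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ro}{\varrho}
\newcommand{\te}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vj}{\mathbf{j}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\bfi}{\boldsymbol\varphi}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dS}{\,\mathrm{d}S}
\newcommand{\io}{\int_\Omega}
\newcommand{\ib}{\int_{\partial\Omega}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Steady solutions to the full Navier--Stokes--Fourier system
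for an ideal gas in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} The large data theory of steady compressible
heat-conducting flows relies on a cold part of the pressure, such as
$\ro^\gamma$ with $\gamma>1$. We remove this term and construct steady
solutions for the ideal gas law $p=\ro\te$ in a bounded three-dimensional
domain with no-slip walls. The total mass, the force and the outer temperature
may be arbitrarily large. One hypothesis near absolute zero is needed: either
the gas receives a positive, arbitrarily small, supply of heat there, or its
heat conductivity grows there.

\section{Introduction}

A steady flow of a viscous heat-conducting gas in a domain
$\Omega\subset\R^3$ is described by the density $\ro$, the velocity $\vu$ and
the absolute temperature $\te$. They obey the balance laws for mass, momentum
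and total energy,
\begin{gather}
\dv(\ro\vu)=0,\label{CE}\\
\dv(\ro\vu\otimes\vu)+\nabla p=\dv\bS+\ro\vf,\label{ME}\\
\dv\Bigl(\bigl(\tfrac12\ro|\vu|^2+\ro e+p\bigr)\vu-\bS\vu
-\kappa(\te)\nabla\te\Bigr)=\ro\vf\cdot\vu+\ro G(x,\te).\label{TE}
\end{gather}
The gas is ideal. Its pressure, specific internal energy and specific entropy
are
\begin{equation}\label{ideal}
p=\ro\te,\qquad e=c_v\te,\qquad s=c_v\ln\te-\ln\ro,\qquad c_v>0 .
\end{equation}
The viscous stress is Newtonian,
\[
\bS=\bS(\te,\nabla\vu)=\mu(\te)\Bigl(\nabla\vu+\nabla^T\vu
-\tfrac23\dv\vu\,\Id\Bigr)+\eta(\te)\dv\vu\,\Id ,
\]
where $\mu,\eta\in C^1[0,\infty)$ satisfy, with positive constants $c$ and $C$,
\begin{equation}\label{visc}
c(1+\te)\le\mu(\te)\le C(1+\te),\qquad c\le\eta(\te)\le C(1+\te).
\end{equation}
The force $\vf$ belongs to $L^\infty(\Omega;\R^3)$. The heat supply $G$ is
non-negative, bounded, measurable in $x$ and continuous in $\te$. We prescribe
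\begin{equation}\label{BC}
\vu=\mathbf 0,\quad -\kappa(\te)\partial_\vn\te=L(\te-\Theta_0)
\quad\text{on }\partial\Omega,\qquad \io\ro\dx=M,
\end{equation}
where $L>0$ is a constant and
$0<\underline\Theta\le\Theta_0\in L^1(\partial\Omega)$. For the heat
conductivity $\kappa\in C^1(0,\infty)$ we distinguish two cases. In the first
one $\kappa$ has the usual growth and very cold gas is heated:
\begin{equation}\label{H1}
\begin{gathered}
c(1+\te^m)\le\kappa(\te)\le C(1+\te^m),\\
G(x,\te)\ge G_0\ \text{ for }\te\le\te_*,\quad\text{with some }G_0,\te_*>0 .
\end{gathered}
\end{equation}
In the second one $G$ may vanish identically, and
\begin{equation}\label{H2}
c(\te^{-\ell}+\te^m)\le\kappa(\te)\le C(\te^{-\ell}+\te^m).
\end{equation}

The first large data result for steady heat-conducting flows is due to Lions
\cite{Lions}, who assumed a bound on the density in $L^q$, with $q$ large,
instead of prescribing the mass. Solutions with a given mass were found in
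\cite{MP} for $p=\ro^\gamma+\ro\te$ with $\gamma>3$. The exponent was lowered
in \cite{NP,JNP}, and variational entropy solutions are now known for every
$\gamma>1$, under conditions on $m$ which degenerate as $\gamma\to1$; see the
survey \cite{MPZ}. More recent papers keep the term $\ro^\gamma$ \cite{KPPS} or
use a hard sphere law \cite{CFJP,GP}. The ideal gas is considered in
\cite{Cons}, with a truncated pressure or under an assumed bound on the
density. As far as we know, no existence theorem for
\eqref{CE}--\eqref{BC} with large data has been available.

We start from the way Axmann and Pokorn\'y \cite{AP}, following \cite{FMNP},
estimate time-periodic flows, for which no initial energy is given either. The
entropy balance controls the dissipation. The heat exchange through the
boundary controls the temperature by the work of the force. A pressure estimate
then closes the loop, provided that all terms are sublinear in one quantity.
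Their last step uses the Bogovskii operator and needs $\ro^\gamma$ to absorb
the convective term. We replace that operator by vector fields with a bounded
and non-negative gradient, for which the convective term has a good sign.

These fields come from a Monge--Amp\`ere equation, in the spirit of Serre's
compensated integrability \cite{Serre}. Minty's change of variables makes them
Lipschitz, so that the viscous stress can be estimated. For the kinetic energy
we use potential estimates as in \cite{PS,JZ}, and above all the weighted
version of Plotnikov and Weigant \cite{PW}. Their weights are powers of the
distance to the wall. These are not sufficient here, since the pressure does
not dominate the density, and we localize them to parabolic neighbourhoods of
boundary points.

Section 2 contains the results and the uniform bounds, which are the main part
of the proof. Approximate solutions are built in Section 3, and the limits are
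performed in Section 4. The changes needed for \eqref{H2} are in the Appendix.

\subsection{Definition of the solution}

We write $\norm{\cdot}_q$ and $\norm{\cdot}_{1,q}$ for the norms in
$L^q(\Omega)$ and $W^{1,q}(\Omega)$. A triple $(\ro,\vu,\te)$ is called a
\emph{solution} to \eqref{CE}--\eqref{BC} if it has the following properties.

First, $\ro\ge0$ and $\te>0$ almost everywhere, $\io\ro\dx=M$, and for some
$r>1$
\begin{gather*}
\vu\in W^{1,2}_0(\Omega;\R^3),\qquad \te^{m/2},\ \ln\te\in W^{1,2}(\Omega),\\
\ro,\ p,\ \ro\vu,\ \ro s\vu,\ \bS\vu,\ \kappa\nabla\te,\ \kappa\nabla\ln\te
\in L^r(\Omega),\qquad
\ro|\vu|^3,\ p\vu\in L^r_{\rm loc}(\Omega).
\end{gather*}
Second, \eqref{ME} and \eqref{TE} hold in $\mathcal D'(\Omega)$. With $\ro$ and
$\vu$ extended by zero, \eqref{CE} and its renormalized form
\begin{equation}\label{REN}
\dv(B(\ro)\vu)+\bigl(\ro B'(\ro)-B(\ro)\bigr)\dv\vu=0
\end{equation}
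hold in $\mathcal D'(\R^3)$, for all $B\in C^1[0,\infty)$ with compactly
supported $B'$. Third, the entropy inequality
\begin{multline}\label{EI}
\io\Bigl(\frac{\bS:\nabla\vu+\ro G}{\te}+\kappa|\nabla\ln\te|^2\Bigr)\psi\dx
+\ib\frac{L\Theta_0}{\te}\psi\dS\\
\le\ib L\psi\dS+\io(\kappa\nabla\ln\te-\ro s\vu)\cdot\nabla\psi\dx
\end{multline}
holds for all non-negative $\psi\in C^1(\overline\Omega)$, together with the
global energy balance
\begin{equation}\label{GE}
\ib L(\te-\Theta_0)\dS=\io\ro(\vf\cdot\vu+G)\dx .
\end{equation}
As for the variational entropy solutions of \cite{AP,MPZ}, the thermal boundary
condition is expressed by \eqref{EI} and \eqref{GE}. We require in addition the
local energy balance \eqref{TE}. On the other hand, the kinetic energy is only
required to be locally integrable.

\section{Main results and a-priori bounds}

\subsection{Main results}

In both theorems $\Omega\subset\R^3$ is a bounded domain of class $C^2$, and
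$\mu,\eta,\vf,G,L,\Theta_0$ are as in the Introduction.

\begin{thm}\label{T1}
Let \eqref{H1} hold with $m>2$. Then problem \eqref{CE}--\eqref{BC} has a
solution for every $M>0$.
\end{thm}

\begin{thm}\label{T2}
Let \eqref{H2} hold with $m>2$ and $\ell>6$. Then problem
\eqref{CE}--\eqref{BC} has a solution for every $M>0$.
\end{thm}

\begin{rem}
The Stefan--Boltzmann exponent $m=3$ is included. The numbers $G_0$ and $\te_*$
may be arbitrarily small. Thus Theorem \ref{T1} applies to every $G=G(x)$ with
a positive essential infimum, which is an open dense set among the non-negative
bounded supplies. It also applies to a supply which is switched off above any
chosen positive temperature.
\end{rem}

\begin{rem}
We do not cover the case where $G\equiv0$ and $\kappa$ is bounded near $\te=0$.
The momentum equation controls $\ro\te$ rather than $\ro$, and in three
dimensions a bound on $\ln\te$ in $W^{1,2}$ controls no negative power of
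$\te$. Our estimates would then allow the mass to gather in a small and very
cold set. The lower bound on $\eta$ in \eqref{visc} is used only for the strong
convergence of the density in Section \ref{S:delta}.
\end{rem}

\subsection{A-priori bounds in the case with heat supply}\label{S:ap}

Until the Appendix we assume \eqref{H1} with $m>2$. Let $0<\delta\le1$. By a
\emph{$\delta$-solution} we mean a solution with $\ro\in L^3(\Omega)$ of the
problem in which $p$ and $e$ are replaced by
\[
P=\ro\te+\delta\ro^2\qquad\text{and}\qquad c_v\te+\delta\ro ,
\]
while $s$ is unchanged. Such solutions are constructed in Sections
\ref{S:app} and \ref{S:eps}.

\begin{prop}\label{P:ap}
There are $r>1$ and constants, all independent of $\delta$, such that every
$\delta$-solution satisfies
\begin{gather}
\begin{split}
\norm{\vu}_{1,2}+\norm{\te^{m/2}}_{1,2}&+\norm{\ln\te}_{1,2}
+\norm{\sqrt\kappa}_6+\norm{\sqrt\kappa\,\nabla\ln\te}_2\le C,
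\end{split}\label{B1}\\
\norm{\te^{-1/2}\dv\vu}_2+\norm{\ro}_r+\norm{P}_r+\norm{\ro\vu}_r
+\norm{\ro s\vu}_r\le C,\label{B2}\\
\norm{\ro|\vu|^3+P|\vu|}_{L^r(K)}\le C(K)
\quad\text{for compact }K\subset\Omega.\label{B3}
\end{gather}
\end{prop}

The proof occupies the rest of this section.

\subsubsection{Energy estimates}

We take $\psi=1$ in \eqref{EI}. By \eqref{visc} and Korn's inequality,
\begin{equation}\label{ent}
\norm{\vu}_{1,2}+\norm{\te^{-1/2}\dv\vu}_2+\norm{\sqrt\kappa\,\nabla\ln\te}_2
+\norm{1/\te}_{L^1(\partial\Omega)}\le C .
\end{equation}
In particular $\nabla\te^{m/2}$ and $\nabla\ln\te$ are bounded in $L^2$. The
heat supply gives
\begin{equation}\label{cold}
\io\frac\ro\te\dx\le\frac{L|\partial\Omega|}{G_0}+\frac M{\te_*}.
\end{equation}
On at least half of $\partial\Omega$ the temperature does not exceed twice its
boundary mean, and this mean is controlled by \eqref{GE}. The Poincar\'e
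inequality therefore yields
\begin{equation}\label{Y}
Y:=1+\norm{\te^{m/2}}_{1,2}^{2/m}\le C\Bigl(1+\io\ro|\vu|\dx\Bigr).
\end{equation}
Since $\norm{\te}_{3m}\le CY$, we also have
\begin{equation}\label{Sq}
\norm{\bS}_{6m/(3m+2)}\le CY,\qquad\text{where }\ \frac{6m}{3m+2}>\frac32 .
\end{equation}

\subsubsection{Estimates near the boundary}

The momentum equation reads $\dv(\bA-\bS)=\ro\vf$, where
\[
\bA=\ro\vu\otimes\vu+P\,\Id\ \ge\ P\,\Id\ \ge\ 0 .
\]
Let $d\in C^2(\overline\Omega)$ be positive in $\Omega$ and equal to the
distance from $\partial\Omega$ on the set $\{d\le t_0\}$, with $t_0>0$ small.
We fix
\[
0<\alpha\le\frac{m-2}{16m},\qquad a=\frac12+\alpha,\qquad b=\frac14-2\alpha .
\]
Then $0<b<a<\frac9{16}$, and
\begin{equation}\label{ab}
a-b<\frac{m-1}{2m},\qquad \frac{b+1/2}3<\frac{1-a}2 .
\end{equation}
To each $\xi\in\partial\Omega$ we attach the weights
\[
\omega=d+|x-\xi|^2,\qquad U=U_\xi=d^{\,a}\omega^{b-a},\qquad
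V=V_\xi=U\sqrt d .
\]
As $d\le\omega\le C$, they satisfy
\begin{equation}\label{Ubd}
c\,d^{\,a}\le U\le d^{\,b}.
\end{equation}
All estimates below are uniform in $\xi$. They are expressed through the
quantity
\[
X=Y+\sup_{\xi\in\partial\Omega}\io U_\xi\tr\bA\dx\ \ge1,
\]
which is finite because $\bA\in L^{3/2}(\Omega)$. Our aim is to bound $X$ by a
sublinear power of itself.

\begin{lem}\label{L:wall}
We have
\begin{equation}\label{wall}
\io\frac Ud\,\bigl(P+\bA\nabla d\cdot\nabla d\bigr)\dx\le CX .
\end{equation}
Moreover, for every $\bfi\in C^1(\overline\Omega;\R^3)$,
\begin{equation}\label{test}
\io V\,\bA:\nabla\bfi\dx\le CX\norm{\bfi}_\infty+C\io|\bS|\,|\nabla\bfi|\dx .
\end{equation}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{Swall}
\io|\bS|\,\frac Ud\dx\le C\norm{(1+\te)U/d}_2\le CY .
\end{equation}
The first inequality follows from \eqref{ent}. For the second one, only the set
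$\{d<t_0\}$ matters. On $\Sigma_t=\{d=t\}$ the trace theorem, applied to
$\te^{m/2}$, gives $\norm{1+\te}_{L^{2m}(\Sigma_t)}\le CY$ uniformly in
$t<t_0$. With $m'=m/(m-1)$ we obtain
\[
\int_{\Sigma_t}(1+\te)^2\frac{U^2}{d^2}\dS\le CY^2t^{2a-2}
\Bigl(\int_{\Sigma_t}|x-\xi|^{-4(a-b)m'}\dS\Bigr)^{1/m'} .
\]
The last integral is bounded, because $4(a-b)m'<2$ by \eqref{ab}. Since
$2a-2>-1$, integration in $t$ proves \eqref{Swall}.

Next, put $A_n=\bA\nabla d\cdot\nabla d$. Since $\bA\ge0$, we have
$|\bA\nabla d|^2\le A_n\tr\bA$. Furthermore
\begin{equation}\label{gradU}
\frac{\nabla U}U=\Bigl(\frac ad-\frac{a-b}\omega\Bigr)\nabla d
-2(a-b)\frac{x-\xi}\omega ,
\end{equation}
where the coefficient of $\nabla d$ lies between $b/d$ and $a/d$, and
$|x-\xi|/\omega\le d^{-1/2}$. Hence $|\nabla U|\le CU/d$ and
\[
\bA\nabla d\cdot\nabla U\ge b\,\frac UdA_n
-CU\Bigl(\frac{A_n}d\tr\bA\Bigr)^{1/2}\ge\frac b2\,\frac UdA_n-CU\tr\bA .
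\]
For $h>0$ the field $(U-h)_+\nabla d$ is Lipschitz and compactly supported, so
it may be used in the momentum equation. We get
\[
\frac b2\int_{\{U>h\}}\frac UdA_n\dx
\le C\io\Bigl(U\tr\bA+|\bS|\frac Ud+\ro\Bigr)\dx\le CX,
\]
and we let $h\to0$. Now $P\le A_n$ on $\{d\le t_0\}$, and $P/d\le C\tr\bA$
elsewhere. This gives \eqref{wall}.

Finally, \eqref{gradU} implies $|\nabla V|\le CU/d$ and
\[
|\bA\nabla V|\le C\,\frac Vd\,|\bA\nabla d|+C\frac V{\sqrt d}\tr\bA
\le C\,\frac UdA_n+CU\tr\bA .
\]
We test the momentum equation by $(V-h)_+\bfi$ and let $h\to0$. The terms
containing $\nabla V$ or $\vf$ are bounded by $CX\norm{\bfi}_\infty$, and
\eqref{test} follows.
\end{proof}

\subsubsection{Pressure estimates}

The next lemma takes the place of the Bogovskii operator.

\begin{lem}\label{L:MA}
For every compact set $E\subset\Omega$ with $|E|>0$ there is
$\bfi\in C^\infty(\overline\Omega;\R^3)$ with symmetric gradient such that
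\begin{gather*}
0\le\nabla\bfi\le\Id\ \text{ in }\Omega,\qquad \dv\bfi\ge\tfrac12\ \text{ on }E,\\
\norm{\bfi}_\infty\le C|E|^{1/3},\qquad\norm{\nabla\bfi}_3\le C|E|^{1/9}.
\end{gather*}
The constant depends only on $\Omega$.
\end{lem}

\begin{proof}
We may assume that $|E|$ is small, as otherwise $\bfi(x)=x$ will do. Let
$\overline\Omega\subset B_R$. Choose $g\in C_c^\infty(\R^3)$ with $0\le g\le1$,
$g=1$ on $E$ and $\int g\le2|E|$. Consider the problem
\begin{equation}\label{MA}
\det\nabla^2w=|E|+g(x+\nabla w)\ \text{ in }B_{R+2},\qquad
w=0\ \text{ on }\partial B_{R+2}.
\end{equation}
We use the following case of \cite[Theorem 7.1]{CNS}: if $H$ is smooth,
positive and bounded, and the Dirichlet problem for
$\det\nabla^2w=H(x,\nabla w)$ in a ball has a smooth strictly convex
subsolution with the given boundary values, then it has a convex solution which
is smooth in the closed ball. For \eqref{MA}, such a subsolution is
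$|x|^2-(R+2)^2$.

As $w$ is convex, the map $F(x)=x+\nabla w(x)$ is a diffeomorphism onto its
image, and $\det\nabla F\ge1$. Therefore
\[
\int_{B_{R+2}}\det\nabla^2w\dx\le C|E|+\int_{B_{R+2}}g(F)\det\nabla F\dx\le C|E| .
\]
Aleksandrov's maximum principle \cite[Lemma 9.2]{GT} gives
$\max|w|\le C|E|^{1/3}$. By convexity, $|\nabla w|\le C|E|^{1/3}<1$ on
$\overline B_{R+1}$. For $y\in\overline B_R$, the map
$x\mapsto y-\nabla w(x)$ thus has a fixed point in $\overline B_{R+1}$, which
means that $\overline B_R\subset F(\overline B_{R+1})$. We define
\[
\bfi=\nabla w\circ F^{-1},\qquad\text{so that}\qquad
(\nabla\bfi)\circ F=\nabla^2w\,(\Id+\nabla^2w)^{-1}.
\]
This matrix is symmetric, with eigenvalues in $[0,1]$, and
$|\bfi|\le C|E|^{1/3}$ on $\overline B_R$. If $F(x)\in E$, then
$\det\nabla^2w(x)\ge1$. Hence $\nabla^2w(x)$ has an eigenvalue at least $1$,
and $\dv\bfi(F(x))\ge\frac12$. Finally, the divergence theorem gives
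\[
\int_{B_R}|\nabla\bfi|^3\dx\le C\int_{B_R}\dv\bfi\dx\le C|E|^{1/3}.\qedhere
\]
\end{proof}

For this field $\bA:\nabla\bfi\ge P\dv\bfi\ge\frac12P\,1_E$. From \eqref{test}
and \eqref{Sq} we obtain
\begin{equation}\label{VPE}
\int_EVP\dx\le CX|E|^{1/9},
\end{equation}
first for compact and then for all measurable $E\subset\Omega$. By \eqref{Ubd},
$V\ge c\,d^{\,a+1/2}$ and $U/d\ge c\,d^{\,a-1}$. Put $\tau=\frac23(1-a)$, so
that $\tau>\frac14$. H\"older's inequality, \eqref{VPE} and \eqref{wall} give
\[
\int_EP\dx\le\Bigl(\int_Ed^{\,a+1/2}P\dx\Bigr)^{\tau}
\Bigl(\io d^{\,a-1}P\dx\Bigr)^{1-\tau}\le CX|E|^{1/36}.
\]
This is a bound in weak $L^{36/35}$, and consequently
\begin{equation}\label{PL}
\norm{P}_{40/39}\le CX .
\end{equation}
We also have $\io\sqrt P\dx\le\io(\sqrt{\ro\te}+\ro)\dx\le C\sqrt Y$.
Interpolation with \eqref{PL} yields
\begin{equation}\label{P1}
\io P\dx\le CY^{1/41}X^{40/41}.
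\end{equation}

To pass from the pressure to the density, note that
$\ro\le\sqrt P\sqrt{\ro/\te}$. Hence \eqref{cold}, \eqref{PL} and \eqref{wall}
imply
\begin{equation}\label{dens}
\norm{\ro}_{r_0}\le CX,\qquad\io\ro\,(U/d)^{1/2}\dx\le CX^\lambda,
\end{equation}
with $r_0=\frac{80}{79}$ and $\lambda=\frac12$. Below we use only that $r_0>1$
and $\lambda<1$.

\subsubsection{Kinetic energy estimates}

\begin{lem}\label{L:trace}
Let $0<\sigma<1$. Then for all $v\in W^{1,2}(\R^3)$
\begin{equation}\label{trace}
\io\Bigl(\frac{V\tr\bA}X\Bigr)^{1-\sigma}v^2\dx
\le C(\sigma)\int_{\R^3}|\nabla v|^2\dx .
\end{equation}
Moreover,
\begin{equation}\label{traceu}
\io\Bigl(\frac{d^{\,b+1/2}\tr\bA}X\Bigr)^{1-\sigma}|\vu|^2\dx\le C(\sigma).
\end{equation}
\end{lem}

\begin{proof}
For $x_0\in\R^3$ and $R>0$ let $\bfi=(x-x_0)(R^2+|x-x_0|^2)^{-1/2}$. Then
$|\bfi|\le1$ and $0\le\nabla\bfi\le|x-x_0|^{-1}\Id$, while
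$\nabla\bfi\ge(3R)^{-1}\Id$ on $B_R(x_0)$. By \eqref{Sq},
$\io|\bS|\,|x-x_0|^{-1}\dx\le CY$. Thus \eqref{test} gives
\[
\int_{\Omega\cap B_R(x_0)}V\tr\bA\dx\le CXR .
\]
Let $g=1_\Omega\min\{n,(V\tr\bA/X)^{1-\sigma}\}$, $n\in\mathbb N$. H\"older's
inequality shows that $\int_{B_R(x_0)}g\le CR^{1+2\sigma}$. Summing over dyadic
annuli, we see that $\Psi=1+g*(4\pi|x|)^{-1}$ is bounded by a constant
$C(\sigma)$ independent of $n$. For $v\in C_c^\infty(\R^3)$ we multiply
$-\Delta\Psi=g$ by $v^2/\Psi$ and find
\[
\int_{\R^3}\frac{gv^2}\Psi\dx
=\int_{\R^3}\Bigl(|\nabla v|^2-\Bigl|\nabla v-\frac{v\nabla\Psi}\Psi\Bigr|^2\Bigr)\dx
\le\int_{\R^3}|\nabla v|^2\dx .
\]
Density and the limit $n\to\infty$ give \eqref{trace}.

Now take a Whitney covering of $\Omega$ by balls $B_i$ with centres $x_i$ and
radii $\frac14\operatorname{dist}(x_i,\partial\Omega)$, such that the doubled
balls $2B_i$ have bounded overlap. Let $\xi_i\in\partial\Omega$ be a point
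nearest to $x_i$. On $B_i$ we have $|x-\xi_i|^2\le Cd$, hence
$V_{\xi_i}\ge c\,d^{\,b+1/2}$. We apply \eqref{trace} with $\xi=\xi_i$ to the
components of $\vu$, multiplied by a cut-off function supported in $2B_i$:
\[
\int_{B_i}\Bigl(\frac{d^{\,b+1/2}\tr\bA}X\Bigr)^{1-\sigma}|\vu|^2\dx
\le C\int_{2B_i}\Bigl(|\nabla\vu|^2+\frac{|\vu|^2}{d^2}\Bigr)\dx .
\]
Summation over $i$, Hardy's inequality and \eqref{ent} prove \eqref{traceu}.
\end{proof}

The loss $\sigma$ is repaired by the higher integrability found above. For
$Q,Z\ge0$ and $t>1$, H\"older's inequality reads
\begin{equation}\label{Hol}
\io QZ^\tau\dx\le\Bigl(\io Q^{1-\sigma}Z\dx\Bigr)^\tau
\Bigl(\io Q^t\dx\Bigr)^{1-\tau},\qquad\tau=\frac{t-1}{t-1+\sigma},
\end{equation}
and $\tau\to1$ as $\sigma\to0$. We take $Q=d^{\,b+1/2}\ro/X$,
$Z=|\vu|^{4-2\sigma}$ and $t=r_0$. Since $\ro|\vu|^2\le\tr\bA$, both factors
are bounded by \eqref{traceu} and \eqref{dens}. Therefore
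\begin{equation}\label{mom}
\io d^{\,b+1/2}\ro|\vu|^q\dx\le C(q)X\qquad\text{for all }0<q<4 .
\end{equation}
In the same way, the choice $Q=d^{\,b+1/2}P/X$, $Z=|\vu|^2$,
$t=\frac{40}{39}$ gives
\begin{equation}\label{Pu}
\io d^{\,b+1/2}P|\vu|^{3/2}\dx\le CX .
\end{equation}

\subsubsection{Closing the estimates}

Choose $q\in(3,4)$ close to $4$ and $r_1\in(1,2)$ close to $1$, so that
\begin{equation}\label{wts}
U^{\frac q{q-2}}d^{-\frac{2b+1}{q-2}}\le C(U/d)^{1/2},\qquad
d^{-\frac{r_1(b+1/2)}{q-r_1}}\le C(U/d)^{1/2}.
\end{equation}
This is possible. In the first inequality, $U\le d^{\,b}$ shows that the
quotient of the two sides is at most a power of $d$ whose exponent tends to
$b/2>0$ as $q\to4$. The second one follows from $U/d\ge c\,d^{\,a-1}$ and the
second condition in \eqref{ab}.

We apply H\"older's inequality with respect to the measure $\ro\dx$ and use
\eqref{mom}, \eqref{wts} and \eqref{dens}:
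\[
\io U\ro|\vu|^2\dx\le CX^{\frac2q+\lambda(1-\frac2q)},\qquad
\io\ro|\vu|^{r_1}\dx\le CX^{\frac{r_1}q+\lambda(1-\frac{r_1}q)} .
\]
Both exponents are at most $\lambda_1=(2+\lambda)/3<1$. By \eqref{Y},
$Y\le CX^{\lambda_1}$. The definition of $X$ and \eqref{P1} now give
\[
X\le CX^{\lambda_1}+CX^{(40+\lambda_1)/41},\qquad\text{hence}\qquad X\le C .
\]

Estimate \eqref{B1} follows from \eqref{ent} and the bound on $Y$, since
$|\ln\te|\le\te+1/\te$ on $\partial\Omega$. The bounds on $P$ and $\ro$ are
\eqref{PL} and \eqref{dens}. For every $n\in\mathbb N$,
\begin{equation}\label{smom}
\io\ro|s|^n\dx\le C(n),
\end{equation}
because $\ro|s|^n\le C(n)(1+\ro^{r_0}+\ro\te+\ro/\te)$. Hence $\ro|s\vu|^t$ is
bounded in $L^1$ for $1<t<r_1$.

Finally, suppose that $Q\ge0$ is bounded in a Lebesgue space with exponent
greater than one, and that $QZ^t$ is bounded in $L^1$ for some $t>1$. Then
$QZ=(QZ^t)^{1/t}Q^{1-1/t}$ is bounded in some $L^r$ with $r>1$. We apply this
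in $\Omega$ to $(Q,Z)=(\ro,|\vu|)$ and $(\ro,|s\vu|)$. On compact sets,
\eqref{mom} and \eqref{Pu} allow us to apply it to $(\ro,|\vu|^3)$ and
$(P,|\vu|)$. This proves \eqref{B2}, \eqref{B3} and Proposition \ref{P:ap}.

\section{Approximation}\label{S:app}

\subsection{Approximation scheme}

For $G=0$ and a pressure with a cold part, existence results can be found in
\cite{NP,MPZ}. Since the heat supply is essential for us, we include a
construction of $\delta$-solutions.

Fix $\delta$ and let $0<\ep\le1$. Let $\Pi=\Pi_\ep$ be the Neumann heat
semigroup of $\Omega$ at time $\ep$. It is symmetric, preserves positivity and
constants, is a contraction in every $L^q$, and maps $L^1(\Omega)$ boundedly
into $C^1(\overline\Omega)$. As $\ep\to0$, it converges strongly to the
identity in $L^1(\Omega)$ and in $C(\overline\Omega)$. We define a regularized
temperature $\tilde\te$ by
\begin{equation}\label{tilde}
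\frac1{1+\tilde\te}=\Pi\Bigl(\frac1{1+\te}\Bigr).
\end{equation}
Both $\te$ and $1/\te$ are convex functions of $1/(1+\te)$. Jensen's inequality
thus gives
\begin{equation}\label{Jen}
\tilde\te\le\Pi\te,\qquad 1/\tilde\te\le\Pi(1/\te).
\end{equation}
Choose $\Theta_\ep\in C^1(\partial\Omega)$ with
$\Theta_\ep\ge\underline\Theta$ and
$\norm{\Theta_\ep-\Theta_0}_{L^1(\partial\Omega)}\le\ep$. We write
\[
\vj=\ro\vu-\ep\nabla\ro,\qquad\tilde\bS=\bS(\tilde\te,\nabla\vu),\qquad
H=\Pi(\tilde\bS:\nabla\vu)+2\ep\delta|\nabla\ro|^2\ge0,
\]
and consider the system
\begin{gather}
\dv\vj=0,\qquad\io\ro\dx=M,\label{A1}\\
(\vj\cdot\nabla)\vu+\nabla P=\dv\tilde\bS+\ro\vf,\label{A2}\\
c_v\,\vj\cdot\nabla\te+\ro\te\dv\vu-\dv(\kappa(\te)\nabla\te)=H+\ro G(x,\te),
\label{A3}
\end{gather}
with $\partial_\vn\ro=0$, $\vu=\mathbf0$ and
$-\kappa(\te)\partial_\vn\te=L(\te-\Theta_\ep)$ on $\partial\Omega$.

Strong solutions with $\ro,\te>0$ satisfy three identities. Multiplying
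\eqref{A1} by $B'(\ro)$ we get
\begin{equation}\label{Aren}
\dv\bigl(B(\ro)\vu-\ep\nabla B(\ro)\bigr)+(\ro B'-B)\dv\vu
+\ep B''|\nabla\ro|^2=0 .
\end{equation}
Dividing \eqref{A3} by $\te$ and using \eqref{Aren} with $B=\ro\ln\ro$ we
obtain
\begin{equation}\label{Aent}
\dv\bigl(\ro s\vu+\ep(1-s)\nabla\ro-\kappa\nabla\ln\te\bigr)
=\frac{H+\ro G}\te+\kappa|\nabla\ln\te|^2+\ep\frac{|\nabla\ro|^2}\ro .
\end{equation}
The sum of \eqref{A2} multiplied by $\vu$, of \eqref{A3}, and of \eqref{Aren}
with $B=\delta\ro^2$ is
\begin{multline}\label{Aen}
\dv\Bigl(\bigl(\tfrac12|\vu|^2+c_v\te\bigr)\vj+(P+\delta\ro^2)\vu
-2\ep\delta\ro\nabla\ro-\tilde\bS\vu-\kappa\nabla\te\Bigr)\\
=\ro\vf\cdot\vu+\ro G+\Pi(\tilde\bS:\nabla\vu)-\tilde\bS:\nabla\vu .
\end{multline}

\subsection{Existence of approximate solutions for fixed parameters}

\begin{prop}\label{P:app}
Problem \eqref{A1}--\eqref{A3} has a solution with
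$\ro,\vu,\te\in W^{2,6}(\Omega)$ and $\ro,\te>0$ in $\overline\Omega$. With
constants depending on $\delta$ but not on $\ep$, it satisfies \eqref{B1} and
\begin{equation}\label{Aest}
\norm{\ro}_3+\norm{\vj}_2+\norm{\tilde\te}_6+\norm{\tilde\bS:\nabla\vu}_1
+\ep\io\frac{|\nabla\ro|^2}\ro\dx\le C(\delta).
\end{equation}
\end{prop}

\begin{proof}
We use the Leray--Schauder theorem \cite[Theorem 11.6]{GT}. It says that if
$\mathcal X$ is a Banach space,
$\mathcal T:\mathcal X\times[0,1]\to\mathcal X$ is continuous and compact,
$\mathcal T(\cdot,0)=0$, and the fixed points of the maps
$\mathcal T(\cdot,\tau)$ are uniformly bounded, then $\mathcal T(\cdot,1)$ has
a fixed point.

\emph{Step 1: the map.} Let $\mathcal X$ consist of the pairs
$(\vv,z)\in C^1(\overline\Omega;\R^3\times\R)$ with $\vv=\mathbf0$ on
$\partial\Omega$. Consider the Neumann problem $\ep\Delta\ro=\dv(\ro\vv)$. By
the maximum principle its adjoint has only constant solutions, so its own
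solution space is one-dimensional. If $\ro$ is a solution, Kato's inequality
shows that $|\ro|$ is a weak subsolution. The test function $1$ shows that
$|\ro|$ is in fact a solution. By the strong maximum principle and Hopf's
lemma, there is therefore exactly one solution $\ro[\vv]$ of mass $M$, and it
is positive in $\overline\Omega$. The estimate
$\ep\norm{\nabla\ro}_2\le\norm{\ro\vv}_2$, interpolation with the mass and
elliptic regularity bound $\ro[\vv]$ in $W^{2,6}$ for bounded $\vv$. By
uniqueness, $\ro[\vv]\in C^1(\overline\Omega)$ depends continuously on $\vv$.

Given $(\vv,z,\tau)$, put
\[
\hat\te=\mathrm e^z,\quad\ro=\tau\ro[\vv],\quad\vj=\ro\vv-\ep\nabla\ro,\quad
N=\norm{\dv\vv}_\infty+G_0/\te_*,
\]
and compute $\tilde\te$ from $\hat\te$ by \eqref{tilde}. We solve, one after
the other, the linear problems
\begin{gather*}
-\dv\bS(\tilde\te,\nabla\vu)=\ro\vf-(\vj\cdot\nabla)\vv
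-\nabla(\ro\hat\te+\delta\ro^2),\\
-\dv(\kappa(\hat\te)\nabla\te)+c_v\,\vj\cdot\nabla\te+N\ro\te
=H+\ro G(x,\hat\te)+\ro(N-\dv\vv)\hat\te,
\end{gather*}
with $\vu=\mathbf0$ and
$\kappa(\hat\te)\partial_\vn\te+L\te=L(\tau\Theta_\ep+1-\tau)$ on
$\partial\Omega$. Here $H$ is formed with the new velocity $\vu$. Both problems
are coercive, since $\dv\vj=0$ and $\vj\cdot\vn=0$, and their solutions belong
to $W^{2,6}$. The right-hand side of the second equation is at least $G_0\ro$.
Testing it by $(\underline\te-\te)_+$ gives
\begin{equation}\label{low}
\te\ge\underline\te:=\min\{1,\underline\Theta,G_0/N\}.
\end{equation}
Hence $\mathcal T(\vv,z,\tau)=(\vu,\ln\te)$ is well defined, continuous and
compact. For $\tau=0$ we get $\vu=\mathbf0$ and $\te=1$. For $\tau>0$, a fixed
point solves \eqref{A1}--\eqref{A3} with mass $\tau M$ and outer temperature
$\tau\Theta_\ep+1-\tau$.

\emph{Step 2: bounds independent of $\tau$ and $\ep$.} By the symmetry of $\Pi$
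and \eqref{Jen},
\[
\io\frac H\te\dx\ge\io\frac{\tilde\bS:\nabla\vu}{\tilde\te}\dx
\ge c\norm{\vu}_{1,2}^2 .
\]
Integration of \eqref{Aent} over $\Omega$ therefore bounds $\norm{\vu}_{1,2}$,
$\norm{\sqrt\kappa\,\nabla\ln\te}_2$, $\norm{1/\te}_{L^1(\partial\Omega)}$ and
the last term in \eqref{Aest}. Integration of \eqref{Aen} gives the global
energy balance, and hence \eqref{Y}. Using also
$\ep\norm{\nabla\ro}_2\le\norm{\ro\vu}_2$, we find
\[
Y+\norm{\tilde\te}_6+\norm{\tilde\bS}_{3/2}+\norm{\vj}_2
+\norm{\vu\otimes\vj}_{3/2}\le C(1+\norm{\ro}_3).
\]
The Bogovskii operator \cite[Chapter 10]{FN} provides
$\bfi\in W^{1,3}_0(\Omega;\R^3)$ with $\dv\bfi=\ro-\tau M/|\Omega|$ and
$\norm{\bfi}_{1,3}\le C\norm{\ro}_3$. Since
$(\vj\cdot\nabla)\vu=\dv(\vu\otimes\vj)$, testing \eqref{A2} by $\bfi$ gives
\[
\delta\norm{\ro}_3^3\le C\io P\dx+C(1+\norm{\ro}_3)\norm{\ro}_3
\le C(1+\norm{\ro}_3^2).
\]
So $\norm{\ro}_3\le C(\delta)$. By \eqref{Aren}, $\io\ro^2\dv\vu\dx\le0$.
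Testing \eqref{A2} by $\vu$ thus yields
\[
\io\tilde\bS:\nabla\vu\dx\le\io(\ro\te\dv\vu+\ro\vf\cdot\vu)\dx\le C(\delta).
\]
This proves \eqref{B1} and \eqref{Aest}.

\emph{Step 3: bounds in $\mathcal X$.} Now the constants may depend on $\ep$.
The Neumann estimate $\ep\norm{\nabla\ro}_q\le C\norm{\ro\vu}_q$, used for
$q=2,3,4,6$ in turn, bounds $\ro$ in $W^{1,6}$. Hence $\vj$ is bounded in $L^6$
and $P$ in $W^{1,2}$. By \eqref{tilde} and \eqref{Jen}, $\tilde\te$ is bounded
in $C^1$. Elliptic estimates for \eqref{A2} bound $\vu$ first in $W^{2,3/2}$
and then in $W^{2,2}$. Consequently $\ro$ is bounded in $W^{2,6}$, and $\vj$
and $H$ are bounded in $L^\infty$.

By \eqref{A3}, the function $K=\int_1^\te\kappa$ solves a Neumann problem for
the Laplacian with data bounded in
$L^2(\Omega)\times W^{1/2,2}(\partial\Omega)$. It is bounded in $L^1$ by
\eqref{B1}, and hence in $W^{2,2}$. As $\kappa\ge c$, the temperature is
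bounded in $W^{1,6}$. One more application of the elliptic estimates bounds
$\vu$ and $K$ in $W^{2,6}$. Together with \eqref{low}, this bounds
$(\vu,\ln\te)$ in $\mathcal X$.
\end{proof}

\section{Limit passages}

\subsection{Convergence of the temperature and the effective viscous flux}
\label{S:tools}

In both limits we have a sequence $(\ro_n,\vu_n,\te_n)$ which satisfies
\eqref{B1}, with $\ro_n$ bounded in some $L^r(\Omega)$, $r>1$. Subsequences are
not relabelled, and a bar denotes a weak limit. We may assume that
$\ro_n\rightharpoonup\ro$ in $L^r$, and that $\vu_n$, $\te_n^{m/2}$ and
$\ln\te_n$ converge to $\vu$, $\te^{m/2}$ and $\ln\te$, weakly in $W^{1,2}$ and
almost everywhere. Also $\te_n\to\te$ in $L^1(\partial\Omega)$ and almost
everywhere on $\partial\Omega$. The viscous stress is
$\bS_n=\bS(\tilde\te_n,\nabla\vu_n)$, where $\tilde\te_n$ is given by
\eqref{tilde} in the first limit and equals $\te_n$ in the second. In both
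cases $\tilde\te_n$ is bounded in $L^6$ and tends to $\te$ almost everywhere.

We shall often use the following consequence of Egorov's theorem:
\begin{equation}\label{Eg}
\begin{gathered}
\text{if $g_n\rightharpoonup g$ in $L^1$, $h_n\to h$ a.e., and $g_nh_n$ is
equi-integrable,}\\
\text{then $g_nh_n\rightharpoonup gh$ in $L^1$.}
\end{gathered}
\end{equation}
The fluxes $\bS_n$, $\bS_n\vu_n$, $\kappa(\te_n)\nabla\te_n$ and
$\kappa(\te_n)\nabla\ln\te_n$ are bounded in $L^{6/5}$ by \eqref{B1}. By
\eqref{Eg} they converge weakly to the corresponding expressions in $\vu$ and
$\te$. Egorov's theorem also shows that the integral of a non-negative
quadratic form in $\nabla\vu_n$ or $\nabla\ln\te_n$, with coefficients
converging almost everywhere, is lower semicontinuous. The main remaining task
is the pointwise convergence of the density.

Let $\av{g}=\av{g(z)}$ denote the mean of a function $g$ of the variable
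$z\ge0$ with respect to the Young measure of $\ro_n$. Thus $\av z=\ro$. For
$k\in\mathbb N$ we set
\[
T_k(z)=\frac{kz}{k+z},\qquad
D_k=\av{(z-\ro)T_k}=\Bigl\langle\frac{k^2(z-\ro)^2}{(k+z)(k+\ro)}\Bigr\rangle .
\]
Then $D_k$ increases to the variance $D=\av{(z-\ro)^2}\in[0,\infty]$. If $D=0$
almost everywhere, then $\ro_n\to\ro$ in measure. We also put
\[
\nu=\tfrac43\mu+\eta,\qquad\chi(\te)=\te/\nu(\te),
\]
and note that $\chi(\te)$ is comparable to $\te/(1+\te)$. The following is the
effective viscous flux identity of Lions \cite{Lions}.

\begin{lem}\label{L:EVF}
Let $\dv\vj_n=0$, and let $\vj_n$, $\vu_n\otimes\vj_n$ and $P_n$ be bounded in
$L^r_{\rm loc}(\Omega)$, $r>1$. Suppose that
$\dv(\vu_n\otimes\vj_n+P_n\Id-\bS_n)=\ro_n\vf$. Then for every bounded
continuous $g$
\begin{equation}\label{EVF}
\overline{Pg(\ro)}-\overline P\,\av g
=\nu(\te)\bigl(\overline{g(\ro)\dv\vu}-\av g\dv\vu\bigr)\quad\text{a.e. in }\Omega.
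\end{equation}
\end{lem}

\begin{proof}
We use the Div--Curl lemma \cite[Chapter 10]{FN} on balls compactly contained
in $\Omega$. It says that if two sequences of vector fields converge weakly in
$L^{q_1}$ and $L^{q_2}$, where $1/q_1+1/q_2<1$, and the divergence of the first
and the curl of the second are precompact in some $W^{-1,t}$, $t>1$, then their
scalar product converges weakly to the product of the limits.

Let $g_n=g(\ro_n)$ and $\cR_n=\nabla^2\Delta^{-1}(1_\Omega g_n)$. These
symmetric matrices converge weakly to some $\cR$ in every $L^q$, $q<\infty$.
Their rows are curl-free, and in $\Omega$ we have $\tr\cR_n=g_n$ and
$\dv(\cR_n-g_n\Id)=0$. Let $\vj$ be the weak limit of $\vj_n$. The Div--Curl
lemma and \eqref{Eg} give
\begin{gather*}
(\vu_n\otimes\vj_n+P_n\Id-\bS_n):\cR_n\rightharpoonup
(\vu\otimes\vj+\overline P\,\Id-\bS):\cR,\\
\cR_n\vj_n\rightharpoonup\cR\vj,\qquad
\nabla\vu_n:(\cR_n-g_n\Id)\rightharpoonup\nabla\vu:(\cR-\av g\Id).
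\end{gather*}
Now $(\vu_n\otimes\vj_n):\cR_n=\vu_n\cdot\cR_n\vj_n$ and
\[
\bS_n:\cR_n=2\mu(\tilde\te_n)\nabla\vu_n:(\cR_n-g_n\Id)
+\nu(\tilde\te_n)g_n\dv\vu_n .
\]
By \eqref{Eg}, the convective terms and the terms with $2\mu$ cancel in the
first limit relation. What remains is \eqref{EVF}.
\end{proof}

We also need the lemma of DiPerna and Lions \cite{DL}. If
$0\le\beta\in L^2(\R^3)$, $\vu\in W^{1,2}(\R^3;\R^3)$ and
$\dv(\beta\vu)=F\in L^1(\R^3)$, then
\begin{equation}\label{DL}
\dv(B(\beta)\vu)+\bigl(\beta B'(\beta)-B(\beta)\bigr)\dv\vu=B'(\beta)F
\end{equation}
for all $B\in C^1[0,\infty)$ such that $B$ and $(1+z)B'$ are bounded.

Finally, every pair $(\ro,\vu)$ which satisfies \eqref{REN} has the property
\begin{equation}\label{zero}
\io T_k(\ro)\dv\vu\dx=0 .
\end{equation}
Indeed, for $g\in C_c(0,\infty)$ the function
$B(z)=-z\int_z^\infty g(t)t^{-2}\,\mathrm dt$ is admissible in \eqref{REN}, and
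$zB'-B=g$. Hence $\io g(\ro)\dv\vu\dx=0$, and \eqref{zero} follows by dominated
convergence.

\subsection{Limit $\ep\to0^+$}\label{S:eps}

Let $\delta$ be fixed and take the solutions from Proposition \ref{P:app}. By
\eqref{Aest},
\[
\norm{\ep\nabla\ro_\ep}_{3/2}+\norm{\ep(1-s_\ep)\nabla\ro_\ep}_1
\le C\sqrt\ep\,\bigl(\norm{\sqrt{\ro_\ep}}_6
+\norm{\sqrt{\ro_\ep}\,(1-s_\ep)}_2\bigr)\to0 .
\]
So all parts of the fluxes in \eqref{A1}, \eqref{A2}, \eqref{Aent} and
\eqref{Aen} which contain $\ep\nabla\ro_\ep$ tend to zero in $L^1$. In
particular $\dv(\ro\vu)=0$ in $\R^3$. Since $\ro\in L^3$, \eqref{DL} gives
\eqref{REN}, and \eqref{zero} with $k\to\infty$ gives $\io\ro\dv\vu\dx=0$. On
the other hand, \eqref{Aren} with $B=\ro\ln\ro$ shows that
$\io\ro_\ep\dv\vu_\ep\dx\le0$.

We apply Lemma \ref{L:EVF} with $g=T_k$. Both $z^2$ and $T_k$ are increasing,
so the contribution of $\delta\ro^2$ to the left-hand side of \eqref{EVF} is
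non-negative. Hence
\[
\io\chi(\te)D_k\dx\le\io\bigl(\overline{T_k(\ro)\dv\vu}-\av{T_k}\dv\vu\bigr)\dx
\le\frac{C(\delta)}{\sqrt k}.
\]
In the last step we used the two facts just proved and the inequality
$|T_k(z)-z|\le z^{3/2}/\sqrt k$. Thus $D=0$, and we may assume that
$\ro_\ep\to\ro$ almost everywhere.

The convective fluxes and the pressure are bounded in $L^{6/5}(\Omega)$, so
they converge in $L^1(\Omega)$. For $\psi\in C^1(\overline\Omega)$, the last
two terms of \eqref{Aen} contribute at most
$C(\delta)\norm{\Pi_\ep\psi-\psi}_\infty$, which tends to zero. We obtain the
momentum equation and the local and global energy balances. In \eqref{Aent},
for $\psi\ge0$ and $h>0$,
\[
\io\frac{H_\ep\psi}{\te_\ep}\dx\ge
\io\tilde\bS_\ep:\nabla\vu_\ep\ \Pi_\ep\Bigl(\frac\psi{\te_\ep+h}\Bigr)\dx,
\]
and the last factor tends to $\psi/(\te+h)$ in $L^1$. We use lower
semicontinuity and then let $h\to0$. Fatou's lemma handles the terms
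$\ro G/\te$ and $\Theta_\ep/\te$. This gives \eqref{EI}, so the limit is a
$\delta$-solution.

\subsection{Limit $\delta\to0^+$}\label{S:delta}

Let $(\ro_\delta,\vu_\delta,\te_\delta)$ be $\delta$-solutions. They satisfy
the bounds of Proposition \ref{P:ap}. Since the mass is fixed,
$\delta\ro_\delta^2\to0$ in measure. By \eqref{B2} and \eqref{B3},
\begin{equation}\label{art}
\delta\ro_\delta^2\to0\ \text{ in }L^1(\Omega),\qquad
\delta\ro_\delta^2\vu_\delta\to0\ \text{ in }L^1_{\rm loc}(\Omega).
\end{equation}
Lemma \ref{L:EVF} applies with $\vj_\delta=\ro_\delta\vu_\delta$. Writing
$\chi=\chi(\te)$, we get for bounded continuous $g$
\begin{equation}\label{EVF2}
\overline{g(\ro)\dv\vu}=\av g\dv\vu+\chi\av{(z-\ro)g}.
\end{equation}
From \eqref{B1}, \eqref{B2} and lower semicontinuity,
\begin{equation}\label{divw}
\io\frac{|\dv\vu_\delta|^2}{\chi(\te_\delta)}\dx\le C,\qquad
\io\frac{|\dv\vu|^2}\chi\dx\le C .
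\end{equation}

\subsubsection{Density oscillations and the renormalized continuity equation}

We follow Feireisl's method of the oscillations defect measure \cite{Fe}. For a
pressure which is linear in $\ro$, only a quadratic bound is available. The use
of the variance as an integrable majorant in this situation appears in the work
of Yu \cite{Yu} on planar isothermal flows. Here the variance carries the
degenerate weight $\chi$.

Since $0\le T_k'\le1$, we have
$\av{(T_k-\av{T_k})^2}\le\av{(T_k-T_k(\ro))^2}\le D_k$. By \eqref{EVF2},
\eqref{divw} and the Cauchy--Schwarz inequality,
\[
\io\chi D_k\dx=\lim_{\delta\to0}\io\bigl(T_k(\ro_\delta)-\av{T_k}\bigr)
\dv\vu_\delta\dx\le C\Bigl(\io\chi D_k\dx\Bigr)^{1/2}.
\]
The left-hand side is finite, as $D_k\le k\ro$. Letting $k\to\infty$ we find
\begin{equation}\label{var}
\chi D\in L^1(\Omega).
\end{equation}
In particular $D<\infty$ almost everywhere.

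Note that $zT_k'-T_k=-T_k^2/k$. We apply \eqref{DL} to $\ro_\delta$ with
$B=T_k$, let $\delta\to0$, and use \eqref{EVF2}. The bounded function
$\beta_k=\av{T_k}$, extended by zero, then satisfies in $\R^3$
\[
\dv(\beta_k\vu)=F_k:=\frac{\av{T_k^2}}k\dv\vu
+\chi\,\frac{\av{(z-\ro)(T_k(z)^2-T_k(\ro)^2)}}k .
\]
We have
\[
0\le\frac{T_k(z)^2}k\le T_k(z)\le z,\qquad
0\le\frac{(z-\ro)(T_k(z)^2-T_k(\ro)^2)}k\le2(z-\ro)^2,
\]
and both quotients tend to zero pointwise as $k\to\infty$. Therefore $F_k\to0$
almost everywhere, and $|F_k|\le\beta_k|\dv\vu|+2\chi D$. If $B'$ has compact
support, it follows that
\[
|B'(\beta_k)F_k|\le C(|\dv\vu|+\chi D).
\]
By \eqref{var}, $B'(\beta_k)F_k\to0$ in $L^1$. Since $\beta_k$ increases to
$\ro$, the limit $k\to\infty$ in \eqref{DL} shows that $(\ro,\vu)$ satisfies
\eqref{REN}.

\subsubsection{Strong convergence of the density}

Identity \eqref{zero} now holds both for the $\delta$-solutions and for their
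limit. Together with \eqref{EVF2} it gives
\begin{equation}\label{fin}
\io\chi D_k\dx=\io\bigl(T_k(\ro)-\beta_k\bigr)\dv\vu\dx .
\end{equation}
Taking the mean of $(k+z)T_k(z)=kz$, we get $(k+\ro)\beta_k+D_k=k\ro$. Hence
\[
0\le T_k(\ro)-\beta_k=\frac{D_k}{k+\ro}\le k .
\]
Let $E_k=\{2\dv\vu>k\chi\}$. Outside $E_k$, the integrand on the right of
\eqref{fin} is at most $\frac12\chi D_k$. On $E_k$ it is at most
$k\dv\vu\le2|\dv\vu|^2/\chi$. Thus
\[
\io\chi D_k\dx\le4\int_{E_k}\frac{|\dv\vu|^2}\chi\dx .
\]
Since $\chi>0$ almost everywhere, $|E_k|\to0$, and by \eqref{divw} the
right-hand side tends to zero. Hence $D=0$, and we may assume that
$\ro_\delta\to\ro$ almost everywhere.

By \eqref{B2} and Vitali's theorem, $\ro_\delta$, $P_\delta$,
$\ro_\delta\vu_\delta$ and $\ro_\delta s_\delta\vu_\delta$ converge in
$L^1(\Omega)$ to $\ro$, $\ro\te$, $\ro\vu$ and $\ro s\vu$. In particular
$\io\ro\dx=M$, and \eqref{CE} and \eqref{GE} hold. By \eqref{B3} and
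\eqref{art}, the convective fluxes of momentum and energy converge in
$L^1_{\rm loc}(\Omega)$. With Section \ref{S:tools} this gives \eqref{ME} and
\eqref{TE}. Lower semicontinuity and Fatou's lemma give \eqref{EI}. Theorem
\ref{T1} is proved.

\section*{Appendix -- a-priori bounds in the case without heat supply}

We prove Theorem \ref{T2}. Assume \eqref{H2} with $m>2$ and $\ell>6$, and
define the $\delta$-solutions with the heat supply $G+\delta$.

At both levels of approximation, the entropy estimate bounds
$\nabla\te^{-\ell/2}$ in $L^2(\Omega)$ and $1/\te$ in $L^1(\partial\Omega)$.
The argument which led to \eqref{Y} gives
\begin{equation}\label{neg}
\norm{\te^{-\ell/2}}_{1,2}\le C .
\end{equation}
Thus $\sqrt\kappa$ is bounded in $L^6$, and $\int_1^\te\kappa$ in $L^1$,
whenever $Y$ is bounded. The upper bound on $\kappa$ was used only through
these two facts, and we still have $\kappa\ge c(1+\te^m)$. Sections
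\ref{S:app} and \ref{S:eps}, with $G_0=\delta$ and $\te_*=1$, therefore provide
$\delta$-solutions.

In Section \ref{S:ap}, only estimate \eqref{cold} fails to be uniform in
$\delta$. It was used to derive \eqref{dens} and \eqref{smom}, and we now prove
these in another way. Note that \eqref{wall}, \eqref{VPE}, \eqref{PL} and Lemma
\ref{L:trace} do not depend on them.

Since $\ell>6$, we may take $\alpha$ so small that $\ell>3/(1-a)$. We apply
\eqref{trace} to an extension of $\te^{-\ell/2}$. Then we use \eqref{Hol} with
$Q=VP/X$, $Z=\te^{-\ell}$, $t=\frac{40}{39}$ and a small $\sigma$. This gives
\[
\io VP\te^{-l}\dx\le CX\qquad\text{for some }l>\frac3{1-a}.
\]
Put $W=(U/d)\,d^{\,3/(2l)}=V^{1/l}(U/d)^{1-1/l}$. As $\ro\le P/\te$, H\"older's
inequality and \eqref{wall} yield
\[
\io\ro W\dx\le\Bigl(\io VP\te^{-l}\dx\Bigr)^{1/l}
\Bigl(\io\frac UdP\dx\Bigr)^{1-1/l}\le CX .
\]
For $\frac12<\lambda<1$, the bound $U/d\ge c\,d^{\,a-1}$ implies
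\[
(U/d)^{1/2}\,W^{-\lambda}\le C\,d^{\,(1-a)(\lambda-1/2)-3\lambda/(2l)}.
\]
By the choice of $l$, the exponent is positive if $\lambda$ is close to $1$.
For such $\lambda$,
\[
\io\ro\,(U/d)^{1/2}\dx\le CM^{1-\lambda}\Bigl(\io\ro W\dx\Bigr)^\lambda
\le CX^\lambda,
\]
which is the second part of \eqref{dens}. In particular
$\io d^{\,(a-1)/2}\ro\dx\le CX$. Moreover, by \eqref{VPE},
\[
\int_Ed^{\,a+1/2}\ro\dx\le C\Bigl(\io VP\te^{-l}\dx\Bigr)^{1/l}
\Bigl(\int_EVP\dx\Bigr)^{1-1/l}\le CX|E|^{1/18}.
\]
We interpolate between the last two bounds as in the proof of \eqref{PL}, and
obtain $\norm{\ro}_{r_0}\le CX$ for some $r_0>1$. So \eqref{dens} holds, and
$X\le C$ follows as before.

Finally, \eqref{neg} and the bound on $Y$ show that $\ln\te$ is bounded in
every $L^q(\Omega)$, $q<\infty$. Together with the bound on $\ro$ in $L^{r_0}$,
this gives \eqref{smom}. Proposition \ref{P:ap} thus remains valid, and Section
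\ref{S:delta} completes the proof of Theorem \ref{T2}.

\begin{thebibliography}{99}

\bibitem{AP} \v S. Axmann, M. Pokorn\'y, \emph{Time-periodic solutions to the
full Navier--Stokes--Fourier system with radiation on the boundary}, J. Math.
Anal. Appl. 428 (2015), 414--444.

\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet
problem for nonlinear second-order elliptic equations I. Monge--Amp\`ere
equation}, Comm. Pure Appl. Math. 37 (1984), 369--402.

\bibitem{CFJP} I. S. Ciuperca, E. Feireisl, M. Jai, A. Petrov, \emph{Stationary
solutions of the Navier--Stokes--Fourier system in planar domains with
impermeable boundary}, arXiv:1902.10413.

\bibitem{Cons} L. Consiglieri, \emph{Compressible Navier--Stokes--Fourier flows
at steady-state}, arXiv:2010.03339.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations,
transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

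\bibitem{Fe} E. Feireisl, \emph{On compactness of solutions to the compressible
isentropic Navier--Stokes equations when the density is not square integrable},
Comment. Math. Univ. Carolin. 42 (2001), 83--98.

\bibitem{FMNP} E. Feireisl, P. B. Mucha, A. Novotn\'y, M. Pokorn\'y,
\emph{Time-periodic solutions to the full Navier--Stokes--Fourier system},
Arch. Ration. Mech. Anal. 204 (2012), 745--786.

\bibitem{FN} E. Feireisl, A. Novotn\'y, \emph{Singular Limits in Thermodynamics
of Viscous Fluids}, Birkh\"auser, Basel, 2009.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential
Equations of Second Order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{GP} Z. Guo, M. Pokorn\'y, \emph{Steady compressible
Navier--Stokes--Fourier system with general temperature dependent viscosities
and hard sphere pressure law}, arXiv:2606.04809.

\bibitem{JNP} D. Jessl\'e, A. Novotn\'y, M. Pokorn\'y, \emph{Steady
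Navier--Stokes--Fourier system with slip boundary conditions}, Math. Models
Methods Appl. Sci. 24 (2014), 751--781.

\bibitem{JZ} S. Jiang, C. Zhou, \emph{Existence of weak solutions to the
three-dimensional steady compressible Navier--Stokes equations}, Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire 28 (2011), 485--498.

\bibitem{KPPS} O. Kreml, T. Piasecki, M. Pokorn\'y,
E. Sk\v r\'\i\v sovsk\'y, \emph{Steady compressible Navier--Stokes--Fourier
system with general temperature dependent viscosities I: density estimates
based on Bogovskii operator}, arXiv:2501.14501.

\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics,
Vol. 2: Compressible Models}, Oxford University Press, 1998.

\bibitem{MP} P. B. Mucha, M. Pokorn\'y, \emph{On the steady compressible
Navier--Stokes--Fourier system}, Comm. Math. Phys. 288 (2009), 349--377.

\bibitem{MPZ} P. B. Mucha, M. Pokorn\'y, E. Zatorska, \emph{Existence of
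stationary weak solutions for the heat conducting flows}, arXiv:1511.06521.

\bibitem{NP} A. Novotn\'y, M. Pokorn\'y, \emph{Weak and variational solutions
to steady equations for compressible heat conducting fluids}, SIAM J. Math.
Anal. 43 (2011), 1158--1188.

\bibitem{PS} P. I. Plotnikov, J. Soko\l owski, \emph{Concentrations of
stationary solutions to compressible Navier--Stokes equations}, Comm. Math.
Phys. 258 (2005), 567--608.

\bibitem{PW} P. I. Plotnikov, W. Weigant, \emph{Steady 3D viscous compressible
flows with adiabatic exponent $\gamma\in(1,\infty)$}, J. Math. Pures Appl. 104
(2015), 58--82.

\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and
fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018),
1209--1234.

\bibitem{Yu} C. Yu, \emph{Endpoint compactness and finite-energy weak solutions
for the 2D isothermal compressible Navier--Stokes}, arXiv:2610.12387.

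\end{thebibliography}

\end{document}
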